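# A factor theorem for Brownian filtrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a filtration which is immersed in a Brownian filtration of any dimension, and which has the predictable representation property with respect to an $m$-dimensional Brownian motion, is generated by an $m$-dimensional Brownian motion. This is the continuous-time counterpart of the factor theorems of Ornstein and Vershik, and it answers a question stated as open by Leuridan. We also prove a relative version, and an intrinsic necessary and sufficient condition for a filtration to be Brownian. As applications, we show that maximal Brownian enlargements always exist, that independent complements are automatically Brownian, and that Yor's quadratic martingales always generate Brownian filtrations.

## 1. Introduction

Filtrations are indexed by $[0,\infty)$ and satisfy the usual conditions. We write $\mathcal F^W$ for the filtration generated by a process $W$. Brownian motions have finite or countably infinite dimension, and a filtration generated by one is called *Brownian*.

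A filtration $\mathcal F$ is *immersed* in $\mathcal G$ if every $\mathcal F$-martingale is a $\mathcal G$-martingale. An $\mathcal F$-Brownian motion $\beta$ *represents* $\mathcal F$ if every $Y\in L^2(\mathcal F_\infty)$ equals $EY+\int_0^\infty h\cdot d\beta$ for some $\mathcal F$-predictable $h$. This is the predictable representation property.

### Previous results

In 1979 Yor asked whether a filtration represented by a Brownian motion must be Brownian (see [2]). The answer is no, by Dubins, Feldman, Smorodinsky and Tsirelson [8]. Tsirelson [17] then showed that Walsh's Brownian motion is also a counterexample, using a necessary condition called cosiness. These filtrations cannot even be immersed in a Brownian filtration.

Is that the only obstruction? In two parallel theories it is. Ornstein [15] proved that factors of Bernoulli shifts are Bernoulli. Vershik [18] proved that a poly-adic filtration immersed in a filtration of product type is of product type. Leuridan [12, §2.1] states the Brownian analogue as open:

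> If $\mathcal F$ is immersed in a possibly infinite-dimensional Brownian filtration and is represented by a one-dimensional Brownian motion, is $\mathcal F$ Brownian?

The best previous general result that I know is due to Émery [9]. The answer is yes if $\mathcal F$ is also *Brownian after zero*. This means that there is an $\mathcal F$-Brownian motion whose increments after $s$, together with $\mathcal F_s$, generate $\mathcal F$ on $[s,\infty)$ for every $s>0$. That hypothesis confines the difficulty to time $0+$. For such filtrations Émery also gave a self-coupling criterion. Certain quotients of the Brownian filtration were treated by Malric [14].

### New results

**Theorem A.** *Let $1\le m\le\infty$. If $\mathcal F$ is immersed in a Brownian filtration of any dimension and is represented by an $m$-dimensional Brownian motion, then $\mathcal F$ is generated by an $m$-dimensional Brownian motion.*

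We prove more. A prescribed Brownian motion can be kept as part of the generator, in the spirit of Thouvenot's relative theory [16], and approximate immersions suffice.

Call $\mathcal F$ *separable* if $L^2(\mathcal F_\infty)$ is separable. An *extension* of $\mathcal F$ is a filtration, possibly on another probability space, in which an isomorphic copy of $\mathcal F$ is immersed. We identify $\mathcal F$ with that copy. Isomorphisms are those of measure algebras, as in [2]; they preserve joint laws and stochastic integrals.

**Theorem B.** *Let $\mathcal F$ be separable and represented by a Brownian motion $(A,\beta)$. Here $\beta$ has dimension $1\le m\le\infty$, and $A$ has any dimension or is absent. The following are equivalent.*

- **(a)** *$\mathcal F$ is generated by a Brownian motion $(A,B)$, with $B$ of dimension $m$.*
- **(b)** *Some extension of $\mathcal F$ is generated by a Brownian motion $(A,W)$, with $W$ of any dimension.*
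- **(c)** *For every square-integrable $\mathcal F_\infty$-measurable random vector $Y$ and every $\varepsilon>0$, some extension of $\mathcal F$ has a Brownian motion $(A,W)$ with $\|Y-E[Y\mid A,W]\|_2<\varepsilon$.*

*When these hold, the processes $B$ in (a) form a dense $G_\delta$ in the space of all $m$-dimensional $B$ such that $(A,B)$ is an $\mathcal F$-Brownian motion.*

The topology is $L^2$ convergence of each coordinate at each time. Theorem A is the implication (b)⇒(a) with $A$ absent.

Theorem B yields a criterion that involves only $\mathcal F$. Let $\beta$ represent $\mathcal F$ and have dimension $m$. A *self-joining* of $\mathcal F$ is a filtration with two immersed copies $\mathcal F',\mathcal F''$ of $\mathcal F$. Primes denote copies of variables and processes. The *correlation* of the self-joining is the matrix $\rho_t=d\langle\beta',\beta''\rangle_t/dt$. We call the self-joining *factorized* if
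$$\rho_t=K'_t\,(L''_t)^\top$$
for some $\mathcal F$-predictable operator-valued processes $K_t,L_t:\ell^2\to\mathbb R^m$ whose operator norms are bounded by a constant $r<1$. If $m=\infty$, read $\ell^2$ for $\mathbb R^m$.

**Theorem C.** *Let $\mathcal F$ be separable and represented by a Brownian motion. Then $\mathcal F$ is Brownian if and only if, for every square-integrable $\mathcal F_\infty$-measurable vector $Y$ and every $\varepsilon>0$, some factorized self-joining satisfies $\|Y'-Y''\|_2<\varepsilon$.*

Tsirelson's cosiness asks for the same approximation with only $\|\rho_t\|\le r<1$. So cosiness becomes sufficient once this bound is strengthened to a factorization through Hilbert space. I do not decide whether cosiness itself is sufficient.

Section 7 contains the applications. One of them, the existence of maximal Brownian enlargements, settles a second point left open in [12, §2.4].

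### Idea of the proof

Suppose that $\mathcal F$ is immersed in $\mathcal F^W$ and represented by $\beta$. A piecewise constant rotation turns $W$ into a Brownian motion $(B,V)$ with the same filtration and with $B$ close to $\beta$. We would like to freeze the superfluous noise $V$. But $V$ is slightly correlated with $\beta$, and we have no control on how sensitively $\mathcal F$ depends on this correlation.

The main new step (Section 4) uses two copies of $W$, conditionally independent over $\mathcal F$. We rotate one copy to get $(B,V)$. In the other copy we replace $d\beta$ by $dB$. This produces a new copy of $\mathcal F$ that is *exactly* orthogonal to $V$. It is close to the old copy, by a modulus of continuity fixed *before* the rotation was chosen. Now $V$ can be frozen (Section 3), and Baire's theorem turns approximate generators into exact ones.

Several tools are borrowed. The conditionally independent coupling is the one in the Yamada–Watanabe theorem. The approximation of correlated Brownian motions by orthogonal transforms of one of them comes from Émery [9]; see also [6]. The use of category follows the Burton–Rothstein approach to Ornstein's theory [5].

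## 2. Preliminaries

For families of continuous martingales, $M\perp N$ means that all brackets $\langle M^i,N^j\rangle$ vanish. We write $W^{\le q}=(W^1,\dots,W^q)$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm, and a *contraction* has operator norm at most $1$. Put
$$\|Y\|_0=E[1\wedge|Y|].$$
This quantity is subadditive, is at most $\|Y\|_2$, and metrizes convergence in probability.

A *cylinder function* of a family of paths is a Lipschitz function of finitely many coordinates at finitely many times. Every $\sigma(W)$-measurable random vector is a $\|\cdot\|_0$-limit of cylinder functions of $W$.

A process on $[0,T]$ is *elementary* if, on each interval $(t_{j-1},t_j]$ of a finite deterministic partition, it equals a finitely valued variable known at time $t_{j-1}$. Elementary processes are dense among square-integrable predictable processes.

We use the following standard facts.

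1. If $\mathcal F$ is immersed in $\mathcal G$, then $E[Y\mid\mathcal G_t]=E[Y\mid\mathcal F_t]$ for $Y\in L^1(\mathcal F_\infty)$, and $E[U\mid\mathcal F_\infty]=E[U\mid\mathcal F_t]$ for $U\in L^1(\mathcal G_t)$. In particular, $\mathcal F_\infty=\mathcal G_\infty$ implies $\mathcal F=\mathcal G$.
2. Continuous $\mathcal G$-martingales starting at $0$ with $\langle W^i,W^j\rangle_t=\delta_{ij}t$ form a $\mathcal G$-Brownian motion. Then $W$ represents $\mathcal F^W$, and $\mathcal F^W$ is immersed in $\mathcal G$.
3. Two independent filtrations are immersed in the filtration they generate, which we call their product. Representing families of continuous martingales for the two factors together represent the product.

**Lemma 1.** *Let $\mathcal F$ be immersed in $\mathcal G$ and represented by a Brownian motion $\alpha$. Let $N\perp\alpha$ be a continuous $\mathcal G$-martingale with $EN_t^2<\infty$ for all $t$. Then $N$ is a martingale for $(\mathcal G_t\vee\mathcal F_\infty)_t$.*

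*In particular, if a $\mathcal G$-Brownian motion is orthogonal to $\alpha$, its increments after time $s$ are independent of $\mathcal G_s\vee\mathcal F_\infty$.*

*Proof.* Let $Y$ be bounded and $\mathcal F_\infty$-measurable. The martingale $M_t=E[Y\mid\mathcal G_t]$ is a constant plus an integral against $\alpha$, so $MN$ is a martingale. For $s<t$ and $G\in\mathcal G_s$,
$$E[1_GY(N_t-N_s)]=E[1_G(M_tN_t-M_sN_s)]=0.$$
This proves the first assertion. The second follows from Lévy's characterization in the enlarged filtration. ∎

**Lemma 2 (rotation).** *Let $(A,W)$ and $(A,\gamma)$ be $\mathcal G$-Brownian motions, with $W$ infinite-dimensional and $\gamma$ of finite dimension $p$. Suppose that*
$$\|\gamma_T-E[\gamma_T\mid A,W]\|_2<\varepsilon.$$
*Then there is a $\mathcal G$-Brownian motion $(A,\overline W)$, with each $\overline W^i$ a stochastic integral against $W$, such that*
$$\sigma(A,\overline W)=\sigma(A,W)\qquad\text{and}\qquad\|\gamma_T-\overline W_T^{\le p}\|_2<2\varepsilon.$$

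*Proof.* Since $\gamma\perp A$, the representation of $E[\gamma_T\mid A,W]$ in $\mathcal F^{A,W}$ has no $dA$ term. So there are a finite $q\ge p$ and an $\mathcal F^{A,W}$-elementary $p\times q$ matrix process $K$ with
$$\Big\|\gamma_T-\int_0^TK\,dW^{\le q}\Big\|_2<\varepsilon.$$
Write each value of $K$ as $P\operatorname{diag}(s_1,\dots,s_p)Q$, where $s_i\ge0$, $P$ is orthogonal and $Q$ has orthonormal rows. Put $\widehat K=PQ$.

The matrix $\Gamma=d\langle\gamma,W^{\le q}\rangle/dt$ is a contraction, so $\operatorname{tr}(K\Gamma^\top)\le\sum_i s_i$. Hence
$$\varepsilon^2>E\int_0^T\big(p-2\operatorname{tr}(K\Gamma^\top)+|K|^2\big)dt\ \ge\ E\int_0^T\sum_i(1-s_i)^2dt=E\int_0^T|K-\widehat K|^2dt.$$

Complete $\widehat K$ to an elementary orthogonal $q\times q$ matrix process $O$, and put $O=I$ after time $T$. Define $\overline W^{\le q}=\int O\,dW^{\le q}$, and $\overline W^i=W^i$ for $i>q$. The required estimate follows from the triangle inequality.

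On each interval of the partition, $O$ is a function of $(A,W)$ up to the left endpoint. The formula $dW^{\le q}=O^\top d\overline W^{\le q}$ therefore recovers $W$ from $(A,\overline W)$, one interval at a time. ∎

## 3. Removing orthogonal noise

The next proposition replaces a Brownian motion of an extension by one of $\mathcal F$ itself. At the same time it freezes any noise that is orthogonal both to that Brownian motion and to $\mathcal F$.

**Proposition 3.** *Let $(A,\beta)$ represent $\mathcal F$, with $\beta$ of dimension $m\le\infty$, and let $\mathcal G$ be an extension of $\mathcal F$. Let $B$ have finite dimension $n\le m$, and let $V$ be finite-dimensional or absent. Assume that both $(A,B,V)$ and $(A,\beta,V)$ are $\mathcal G$-Brownian motions.*

*Let $Y$ be an $\mathcal F_\infty$-measurable vector, $g$ a cylinder function, and $\varepsilon>0$. Then there are a deterministic path $v$ and an $n$-dimensional $\mathcal F$-Brownian motion $\widehat B=\int H\,d\beta^{\le q}$, with $q$ finite, such that*
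$$\|Y-g(A,\widehat B,v)\|_0\le\|Y-g(A,B,V)\|_0+\varepsilon.$$

*Proof.* Choose $T$ larger than all the times used by $g$. For a contraction $R$ with $n$ rows, put $S(R)=(I_n-RR^\top)^{1/2}$.

**Step 1: reduction to elementary correlations.** The predictable matrix $R=d\langle B,\beta\rangle/dt$ is a contraction. The martingale $N=B-\int R\,d\beta$ is orthogonal to $(A,\beta,V)$ and has bracket $S^2dt$, where $S=S(R)$.

Enlarge $\mathcal G$ by an independent $n$-dimensional Brownian motion $\xi^0$. With $S^+$ the pseudoinverse of $S$, set
$$\xi=\int S^+dN+\int(I-S^+S)\,d\xi^0.$$
Computing brackets shows that $(A,\beta,V,\xi)$ is a Brownian motion and that
$$B=\int R\,d\beta+\int S(R)\,d\xi.\tag{1}$$

We can approximate $R$ in $L^2([0,T]\times\Omega)$ by elementary contractions with finitely many nonzero columns. To do so, truncate the columns, approximate by elementary processes, and project onto the convex set of contractions. Since $S(\cdot)$ is bounded and continuous, the corresponding processes (1) converge to $B$ in $L^2$ at all times up to $T$.

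It therefore suffices to treat the case in which $R$ is elementary with values in the compact set $\mathcal R$ of $n\times q$ contractions, where $n\le q\le m$ and $q<\infty$. Refine its partition $0=t_0<\dots<t_J=T$ to include the times used by $g$. Let $b_j,y_j,z_j$ be the increments of $B,\beta^{\le q},\xi$ over the $j$th interval. Then
$$b_j=R_jy_j+S(R_j)z_j,$$
where $R_j$ is $\mathcal G_{t_{j-1}}$-measurable. Let $\nu_j$ be the Gaussian law of $z_j$, and let $\mathbf V$ be the vector of values of $V$ on the partition.

**Step 2: backward optimization.** Regard $g$ as a function of $A$, of the increments $x_1,\dots,x_J$ of its second argument, and of the vector $v$ of values of its third argument. Put
$$c_J(v,x_1,\dots,x_J)=1\wedge|Y-g(A,x,v)|.$$
This is an $\mathcal F_\infty$-measurable random function. It takes values in $[0,1]$ and is $\lambda$-Lipschitz for a deterministic $\lambda$. Such functions form a compact metrizable space under locally uniform convergence.

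Given a random function $c_j$ of this kind, let $\pi_j$ be a regular conditional law of $(c_j,y_j)$ given $\mathcal F_{t_{j-1}}$. Define
$$Q_j(v,x_{<j},R)=\iint c\big(v,x_{<j},Ry+S(R)z\big)\,\nu_j(dz)\,\pi_j(dc,dy),$$
$$c_{j-1}(v,x_{<j})=\min_{R\in\mathcal R}Q_j(v,x_{<j},R).$$
The function $Q_j$ is continuous in $R$. So $c_{j-1}$ is an $\mathcal F_{t_{j-1}}$-measurable random function, again $\lambda$-Lipschitz with values in $[0,1]$. The representation property makes $\mathcal F_0$ trivial, so $c_0$ is deterministic.

Fix $j$ and put $s=t_{j-1}$. By Lemma 1, the $\sigma$-field $\mathcal G_s\vee\mathcal F_\infty$, the increments of $V$ after $s$, and the increments of $\xi$ after $s$ are mutually independent. Together with immersion, this shows that the conditional law of $(c_j,y_j,z_j)$ given $\mathcal G_s\vee\sigma(V)$ is $\pi_j\otimes\nu_j$. Consequently
$$Ec_j(\mathbf V,b_{\le j})=EQ_j(\mathbf V,b_{<j},R_j)\ge Ec_{j-1}(\mathbf V,b_{<j}).$$
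We can thus fix a deterministic $v$ with
$$c_0(v)\le Ec_0(\mathbf V)\le\|Y-g(A,B,V)\|_0.\tag{2}$$

**Step 3: rapid switching.** Fix $j$ and a deterministic $R\in\mathcal R$. The vector of singular values of $R$ is a convex combination of sign vectors. Hence $R$ is a finite convex combination of matrices with orthonormal rows.

Divide $(t_{j-1},t_j]$ into $l$ equal pieces. On each piece, use these matrices in turn, for times proportional to their weights. This defines deterministic step functions $H^{R,l}$, with orthonormal rows, that converge weakly in $L^2$ to the constant $R$. Put
$$U_l=\int_{t_{j-1}}^{t_j}H^{R,l}d\beta^{\le q},\qquad U=Ry_j+S(R)z,$$
where $z$ has law $\nu_j$ and is independent of $\mathcal F_\infty$. All the $U_l$ and $U$ have law $\nu_j$. We claim that
$$E\Phi(U_l)\longrightarrow E\Phi(U)\tag{3}$$
for every $\mathcal F_\infty$-measurable random $\lambda$-Lipschitz function $\Phi:\mathbb R^n\to[0,1]$.

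The family $(\beta^{\le q},U_l)$ is Gaussian, and its covariances converge to those of $(\beta^{\le q},U)$. Thus $E[\Psi\varphi(U_l)]\to E[\Psi\varphi(U)]$ whenever $\varphi$ is bounded and continuous and $\Psi$ is a bounded cylinder function of $\beta^{\le q}$. By density this holds for all $\Psi\in L^1(\sigma(\beta^{\le q}))$. By conditioning on $\beta^{\le q}$, it holds for all $\Psi\in L^1(\mathcal F_\infty)$.

This proves (3) when $\Phi$ takes finitely many values in the function space. By compactness, a general $\Phi$ can be approximated by such functions, uniformly on $\Omega$ and on any given ball of $\mathbb R^n$. Since $U_l$ and $U$ have the fixed law $\nu_j$, (3) follows.

**Step 4: forward construction.** Suppose that $\widehat B$ has been constructed in $\mathcal F$ up to time $t_{j-1}$, with increments $\hat b_{<j}$. By minimizing over a large finite subset of $\mathcal R$, choose a finitely valued $\mathcal F_{t_{j-1}}$-measurable $\widehat R$ with
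$$EQ_j(v,\hat b_{<j},\widehat R)\le Ec_{j-1}(v,\hat b_{<j})+\frac{\varepsilon}{2J}.$$
On $(t_{j-1},t_j]$ put $d\widehat B=H^{\widehat R,l}d\beta^{\le q}$. For each value $R$ of $\widehat R$, apply (3) to $\Phi=1_{\{\widehat R=R\}}\,c_j(v,\hat b_{<j},\cdot)$. For large $l$ we get
$$Ec_j(v,\hat b_{\le j})\le Ec_{j-1}(v,\hat b_{<j})+\frac\varepsilon J.$$

After time $T$ put $d\widehat B=d\beta^{\le n}$. The integrand is $\mathcal F$-predictable with orthonormal rows, so $\widehat B$ is an $\mathcal F$-Brownian motion. Summing the last inequality over $j$ and using (2) finishes the proof. ∎

## 4. Making the extra noise exactly orthogonal

In this section and the next, $\mathcal F$ and $(A,\beta)$ are as in Theorem B. By separability, we can fix a $[0,1]$-valued variable $X$ that generates $\mathcal F_\infty$ up to null sets.

**Proposition 4.** *Assume (b) and $m<\infty$. Let $T,\varepsilon>0$. There are an extension $\mathcal G$ of $\mathcal F$, an $m$-dimensional $B$, a finite-dimensional $V$ and a cylinder function $g$ such that $(A,B,V)$ and $(A,\beta,V)$ are both $\mathcal G$-Brownian motions, and*
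$$\big\|(X,\beta_T)-\big(g(A,B,V),B_T\big)\big\|_0<5\varepsilon.$$

*Proof.* Let $\mathcal F$ be immersed in $\mathcal F^{A,W}$. By adding independent coordinates, we may assume that $W$ is infinite-dimensional.

**Step 1: two copies over $\mathcal F$.** Sample $X$, and then sample $(A,W)$ twice, independently, from its conditional law given $X$. Every $\mathcal F_\infty$-measurable variable is a function of $X$, so the two samples induce the same copy of $\mathcal F$. In particular they have the form $(A,W)$ and $(A,\widetilde W)$.

Let $\mathcal Z$ and $\widetilde{\mathcal Z}$ be their filtrations. Then $\mathcal F$ is immersed in both, and $\mathcal Z_\infty$ and $\widetilde{\mathcal Z}_\infty$ are conditionally independent given $\mathcal F_\infty$. Let $\mathcal G$ be the usual augmentation of $(\mathcal Z_t\vee\widetilde{\mathcal Z}_t)_t$.

Both $\mathcal Z$ and $\widetilde{\mathcal Z}$ are immersed in $\mathcal G$. To see this, let $\Psi,U,\widetilde U$ be bounded and measurable for $\mathcal Z_\infty,\mathcal Z_t,\widetilde{\mathcal Z}_t$ respectively. Then
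$$E[\Psi U\widetilde U]=E\big[\Psi U\,E[\widetilde U\mid\mathcal F_\infty]\big]=E\big[\Psi U\,E[\widetilde U\mid\mathcal F_t]\big].$$
The last expression is unchanged when $\Psi$ is replaced by $E[\Psi\mid\mathcal Z_t]$. So $\mathcal Z$-martingales are martingales for $(\mathcal Z_t\vee\widetilde{\mathcal Z}_t)_t$. Being continuous, they are also $\mathcal G$-martingales. The same argument applies to $\widetilde{\mathcal Z}$.

**Step 2: the part of $W$ transverse to $\beta$.** Since $\beta\perp A$, we have $\beta=\int K\,dW$, where $K$ is a $\mathcal Z$-predictable $m\times\infty$ matrix with $KK^\top=I_m$. Define, coordinate by coordinate,
$$N=W-\int K^\top d\beta.$$
Then $N\perp(A,\beta)$ and $d\langle N,N\rangle=(I-K^\top K)\,dt$. We claim that
$$N\perp\widetilde W.\tag{4}$$

For $s<t$, conditional independence and Lemma 1 give
$$E[N^i_t-N^i_s\mid\mathcal Z_s\vee\widetilde{\mathcal Z}_\infty]=E[N^i_t-N^i_s\mid\mathcal Z_s\vee\mathcal F_\infty]=0.$$
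Now write
$$N^i_t\widetilde W^j_t-N^i_s\widetilde W^j_s=(N^i_t-N^i_s)\widetilde W^j_t+N^i_s(\widetilde W^j_t-\widetilde W^j_s).$$
Both terms have conditional mean zero given $\mathcal Z_s\vee\widetilde{\mathcal Z}_s$, the second by Step 1. Thus $N^i\widetilde W^j$ is a continuous martingale, which proves (4).

**Step 3: rotate the second copy.** Write $Y=(X,\beta_T)=f(A,W)$ with $f$ Borel. First fix a cylinder function $f_0$ with
$$\|Y-f_0(A,W)\|_0<\varepsilon.$$
Let $T_1\ge T$ exceed all the times used by $f_0$. Let $\delta\in(0,\varepsilon)$; it will be chosen in terms of $f_0$ and $\varepsilon$ only.

The process $\beta$ is $\sigma(A,\widetilde W)$-measurable. So Lemma 2, applied to $\widetilde W$, gives a $\mathcal G$-Brownian motion $(A,B,\overline V)$ that generates $\widetilde{\mathcal Z}_\infty$, with $B$ of dimension $m$ and
$$\|B_t-\beta_t\|_2<\delta\qquad(t\le T_1).\tag{5}$$
The coordinates of $(B,\overline V)$ are integrals against $\widetilde W$. By (4), $N\perp(B,\overline V)$.

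Since $X$ is $\widetilde{\mathcal Z}_\infty$-measurable, there are a finite subfamily $V$ of $\overline V$ and a cylinder function $g$ with
$$\|X-g(A,B,V)\|_0<\varepsilon.\tag{6}$$

**Step 4: substitute in the first copy.** Define
$$W^*=N+\int K^\top dB=W+\int K^\top d(B-\beta).$$
Because $N\perp B$,
$$d\langle W^*,W^*\rangle=(I-K^\top K)\,dt+K^\top K\,dt=I\,dt.$$
Both $N$ and $B$ are orthogonal to $(A,V)$. Hence $(A,W^*,V)$ is a $\mathcal G$-Brownian motion.

The map $\phi(A,W)\mapsto\phi(A,W^*)$ is an isomorphism from $\mathcal Z$ onto $\mathcal F^{A,W^*}$ that fixes $A$. Denote images under it by a star. The copy $\mathcal F^*$ is immersed in $\mathcal F^{A,W^*}$, hence in $\mathcal G$. Since $\beta^*=\int K^*dW^*$, the process $(A,\beta^*,V)$ is a $\mathcal G$-Brownian motion.

**Step 5: the new copy is close to the old one.** From $KK^\top=I_m$ and (5),
$$\sum_iE|W^{*i}_t-W^i_t|^2=E|B_t-\beta_t|^2<\delta^2\qquad(t\le T_1).$$
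Thus $\|f_0(A,W^*)-f_0(A,W)\|_0\le C\delta$, where $C$ depends only on $f_0$. Choose $\delta$ so that $C\delta<\varepsilon$. Since $(A,W^*)$ has the same law as $(A,W)$, we also have $\|Y^*-f_0(A,W^*)\|_0<\varepsilon$. Hence $\|Y^*-Y\|_0<3\varepsilon$. With (5) and (6), this gives
$$\big\|(X^*,\beta^*_T)-\big(g(A,B,V),B_T\big)\big\|_0<5\varepsilon.$$
The proposition follows by regarding $\mathcal G$ as an extension of $\mathcal F$ through the copy $\mathcal F^*$. ∎

No bound on the Lipschitz constant of $g$ was needed.

## 5. Proof of Theorems A and B

The implications (a)⇒(b)⇒(c) are immediate.

Let $\mathfrak B$ be the set of $m$-dimensional $B$ such that $(A,B)$ is an $\mathcal F$-Brownian motion. It contains $\beta$. Give it the metric
$$d(B,\gamma)=\sum_i\sum_{k\ge1}2^{-i-k}\big(1\wedge\|B^i_k-\gamma^i_k\|_2\big).$$
This metric is complete, because $L^2$ limits of continuous martingales are continuous martingales and their brackets converge in $L^1$.

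The quantity $\|B^i_t-\gamma^i_t\|_2$ is nondecreasing in $t$. Also, for variables with a fixed Gaussian law, convergence in probability implies $L^2$ convergence. So the sets
$$\{B:\|B_T^{\le p}-\gamma_T^{\le p}\|_0<\varepsilon\},\qquad p\le m\text{ finite},\quad T,\varepsilon>0,$$
form a neighbourhood base at $\gamma$. For $\eta>0$, the set
$$\mathfrak U_\eta=\{B\in\mathfrak B:\ \|X-g(A,B)\|_0<\eta\text{ for some cylinder function }g\}$$
is open. A process $B$ belongs to $\bigcap_k\mathfrak U_{1/k}$ exactly when $\sigma(A,B)=\mathcal F_\infty$ up to null sets. By facts 1 and 2, this means that $\mathcal F^{A,B}=\mathcal F$.

By Baire's theorem, both (a) and the final assertion of Theorem B follow if every $\mathfrak U_\eta$ is dense. It therefore suffices to prove the following.

> **(∗)** For all $\gamma\in\mathfrak B$, finite $p\le m$ and $T,\varepsilon>0$, there are $\widehat B\in\mathfrak B$ and a cylinder function $g$ with
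> $$\big\|(X,\gamma_T^{\le p})-\big(g(A,\widehat B),\widehat B_T^{\le p}\big)\big\|_0<6\varepsilon.$$

**Case 1: $m<\infty$ and (b) holds.** Write $\gamma=\int H\,d\beta$. The square matrix $H$ satisfies $HH^\top=I$, so $\beta=\int H^\top d\gamma$. Hence $(A,\gamma)$ also represents $\mathcal F$, and we may use $\gamma$ in place of $\beta$ in Propositions 3 and 4.

Apply Proposition 4. Then apply Proposition 3 to the vector $(X,\gamma_T)$ and the cylinder function $(a,b,v)\mapsto(g(a,b,v),b_T)$. This gives (∗).

**Case 2: $m=\infty$ and (c) holds.** Apply (c) to $(X,\gamma_T^{\le p})$. We may take $W$ infinite-dimensional. By Lemma 2 we may also assume, without changing $\sigma(A,W)$, that $\|W_T^{\le p}-\gamma_T^{\le p}\|_2<2\varepsilon$. Choose a finite $n\ge p$ and a cylinder function $g$ with $\|X-g(A,W^{\le n})\|_0<\varepsilon$.

Apply Proposition 3 with $B=W^{\le n}$ and $V$ absent. It gives an $n$-dimensional Brownian motion $\int H\,d\beta^{\le q}$ that satisfies the inequality in (∗). Appending the coordinates $\beta^{q+1},\beta^{q+2},\dots$ produces the required element of $\mathfrak B$.

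**Case 3: $m<\infty$ and (c) holds.** Let $\mathcal H$ be the product of $\mathcal F$ and $\mathcal F^\zeta$, where $\zeta$ is an independent infinite-dimensional Brownian motion. It is represented by $(A,\beta,\zeta)$.

The filtration $\mathcal H$ satisfies (c). Indeed, finite sums $\sum_iY_i\,\phi_i(\zeta)$, with $Y_i\in L^2(\mathcal F_\infty)$ and $\phi_i$ bounded, are dense in $L^2(\mathcal H_\infty)$. Given finitely many such sums, apply (c) to the vector of all the $Y_i$, and take the product of the resulting extension with $\mathcal F^\zeta$.

By Case 2, $\mathcal H$ is generated by a Brownian motion $(A,W)$. So $\mathcal F$ satisfies (b), and Case 1 applies.

This proves Theorem B. Theorem A follows, since a subfiltration of a Brownian filtration is separable. ∎

## 6. Proof of Theorem C

**Necessity.** Let $\mathcal F=\mathcal F^B$, and write $\beta=\int H\,dB$, where $H$ is a contraction. Take independent copies $B',B^\circ$ of $B$ and put $B''=r^2B'+\sqrt{1-r^4}\,B^\circ$. The resulting self-joining has correlation $r^2H'(H'')^\top$, so it is factorized, with $K=L=rH$.

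As $r\uparrow1$, we have $\|Y'-Y''\|_2\to0$ when $Y$ is a bounded cylinder function of $B$. By density, the same holds for all square-integrable $Y$.

**Sufficiency.** We show that a factorized self-joining passes through Wiener space. The argument is related to uniqueness proofs by Wiener chaos, as in [11].

Fix a factorized self-joining, with data $K,L,r$. On the product of $\mathcal F$ with the filtration of an independent infinite-dimensional Brownian motion $\xi$, the process
$$W^K=\int K^\top d\beta+\int(I-K^\top K)^{1/2}d\xi$$
is an infinite-dimensional Brownian motion. Define a contraction $\Pi_K$ from $L^2(\mathcal F_\infty)$ to the $L^2$ space of Wiener measure by
$$E[Y\mid W^K]=(\Pi_KY)(W^K).$$
Define $\Pi_L$ in the same way.

Let $Y=EY+\int h\cdot d\beta$ and $Z=EZ+\int k\cdot d\beta$ be in $L^2(\mathcal F_\infty)$. Put $u=K^\top h$ and $w=L^\top k$. The bracket of $\int h\cdot d\beta$ with $W^K$ is $\int u\,dt$. Testing against stochastic integrals in $\mathcal F^{W^K}$ shows that the integrand of $E[Y\mid W^K]$ has coordinates
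$$E[u_t^i\mid\mathcal F_t^{W^K}]=E[u^i_t\mid W^K]=(\Pi_Ku^i_t)(W^K)$$
for almost every $t$. The first equality is fact 1. The same holds for $Z$, $w$ and $L$.

By Itô's isometry, the bounded bilinear form $a(Y,Z)=\langle\Pi_KY,\Pi_LZ\rangle$ therefore satisfies
$$a(Y,Z)=EY\,EZ+\int_0^\infty\sum_ia(u_t^i,w_t^i)\,dt.\tag{7}$$
The form $(Y,Z)\mapsto E[Y'Z'']$ also satisfies (7), because $\rho=K'(L'')^\top$. Let $e$ be the difference of the two forms. By Cauchy–Schwarz,
$$|e(Y,Z)|\le\|e\|\int_0^\infty\sum_i\|u^i_t\|_2\|w^i_t\|_2\,dt\le r^2\|e\|\,\|Y\|_2\|Z\|_2.$$
Since $r<1$, we get $e=0$. It follows that
$$\|Y'-Y''\|_2^2=2\|Y\|_2^2-2\langle\Pi_KY,\Pi_LY\rangle\ \ge\ \|Y\|_2^2-\|\Pi_KY\|_2^2=\|Y-E[Y\mid W^K]\|_2^2.$$
Summing over coordinates gives the same inequality for vectors. So the hypothesis implies condition (c) with $A$ absent, and Theorem B applies. ∎

## 7. Applications

Say that a family $M$ of continuous martingales *represents* $\mathcal F$ if constants and square-integrable stochastic integrals against $M$ span a dense subspace of $L^2(\mathcal F_\infty)$. For a Brownian motion this agrees with the earlier definition. We use the following observation.

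> **(P)** Let $\mathcal F\subset\mathcal G$, and let $M$ be a family of $\mathcal F$-adapted continuous $\mathcal G$-martingales. If $M$ represents $\mathcal F$, then $\mathcal F$ is immersed in $\mathcal G$.

Indeed, $E[Y\mid\mathcal G_t]$ is then $\mathcal F_t$-measurable for a dense set of $Y\in L^2(\mathcal F_\infty)$, hence for all of them.

### Maximal enlargements and increasing limits

An $m$-dimensional Brownian filtration immersed in $\mathcal Z$ is *maximal* if no strictly larger $m$-dimensional Brownian filtration is immersed in $\mathcal Z$ [3, 4]. In [12], a maximal enlargement is constructed under the additional hypothesis of complementability after time $0$. That hypothesis is not needed for existence.

**Corollary 5.** *Let $m<\infty$. Every $m$-dimensional Brownian filtration immersed in a Brownian filtration $\mathcal Z$ is contained in a maximal one.*

*Proof.* Let $B$ generate the given filtration. Consider the subfiltrations of $\mathcal Z$ that contain $\mathcal F^B$ and are represented by $B$. The filtration generated by a chain of them is again one, because the union of their $L^2$ spaces is dense in its $L^2$ space. By Zorn's lemma there is a maximal element $\mathcal H$. It is immersed in $\mathcal Z$ by (P), so it is $m$-dimensional Brownian by Theorem A.

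Suppose that $\mathcal H\subset\mathcal F^{C}\subset\mathcal Z$, with $C$ an $m$-dimensional $\mathcal Z$-Brownian motion. Then $B=\int H\,dC$ with $H$ orthogonal, so $B$ represents $\mathcal F^C$. Hence $\mathcal F^C=\mathcal H$. ∎

**Corollary 6.** *Let $m<\infty$, and let $\mathcal F^1\subset\mathcal F^2\subset\cdots$ be $m$-dimensional Brownian filtrations, each immersed in the next. Then the filtration they generate is $m$-dimensional Brownian.*

*Proof.* A generator $B^j$ of $\mathcal F^j$ remains a Brownian motion in the limit filtration. As above, $B^1$ represents every $\mathcal F^j$, and therefore represents the limit. Condition (c) holds with $W=B^j$ for large $j$, by martingale convergence. ∎

### The number of Brownian motions needed

Let $\mathcal F$ be immersed in a Brownian filtration. Its martingales are continuous and have absolutely continuous brackets. Its *multiplicity* $\mu_t(\omega)\in\{0,1,\dots,\infty\}$ is the rank of the matrix $(d\langle M^i,M^j\rangle_t/dt)$, for any countable representing family $M$. This is a predictable process, defined $dt\otimes P$-almost everywhere.

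Pointwise Gram–Schmidt orthonormalization gives a representing family $(\beta^i)$ with
$$d\langle\beta^i,\beta^j\rangle_t=\delta_{ij}1_{\{i\le\mu_t\}}\,dt;\tag{8}$$
see Davis and Varaiya [7]. Multiplicities add under independent products, by fact 3. We regard the trivial filtration as Brownian of dimension $0$.

**Corollary 7.** *Let $\mathcal F$ be immersed in a Brownian filtration.*

1. *$\mathcal F$ is Brownian if and only if $\mu$ is almost everywhere equal to a constant.*
2. *For $d<\infty$, $\mathcal F$ has a $d$-dimensional Brownian extension if and only if $\mu\le d$ almost everywhere.*
3. *The product of $\mathcal F$ with an infinite-dimensional Brownian filtration is Brownian.*

*Proof.* Assertion 1 follows from (8) and Theorem A. Assertion 3 follows from assertion 1. Necessity in assertion 2 is clear from the definition of $\mu$.

For sufficiency, let $\xi$ be an independent $d$-dimensional Brownian motion. For $j\le d$ put
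$$\eta^j=\int1_{\{j>\mu\}}d\xi^j,\qquad\alpha^j=\beta^j+\eta^j.$$
Then $\alpha$ is a $d$-dimensional Brownian motion, and $\beta$ and $\eta$ are integrals of $\mathcal F$-predictable processes against $\alpha$. Let $\mathcal H$ be generated by $\mathcal F$ and $\eta$. For a deterministic, compactly supported step function $f$, consider the bounded martingale
$$\mathcal E_t=\exp\Big(\mathrm i\int_0^tf\cdot d\eta+\frac12\int_0^t\sum_{\mu_s<j\le d}f_j(s)^2\,ds\Big).$$
The second term in the exponent is bounded and $\mathcal F_\infty$-measurable. So the variables $Y\mathcal E_\infty$, with $Y$ bounded and $\mathcal F_\infty$-measurable, span a dense subspace of complex $L^2(\mathcal H_\infty)$.

The martingales $E[Y\mid\mathcal F_t]$ and $\mathcal E_t$ are orthogonal. By the product rule, $Y\mathcal E_\infty$ is a constant plus the integral of an $\mathcal H$-predictable process against $\alpha$. Thus $\alpha$ represents $\mathcal H$.

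By (P), $\mathcal H$ is immersed in the product of the ambient Brownian filtration with $\mathcal F^\xi$, and $\mathcal F$ is immersed in $\mathcal H$. Theorem A shows that $\mathcal H$ is $d$-dimensional Brownian. ∎

### Complementability

Following [4, 12], call a $\mathcal Z$-Brownian motion $A$ *complementable in $\mathcal Z$* if some Brownian motion $(A,C)$ generates $\mathcal Z$.

**Corollary 8.** *Let $\mathcal Z$ be an $n$-dimensional Brownian filtration, and let $A$ be a $k$-dimensional $\mathcal Z$-Brownian motion, with $k<n<\infty$.*

1. *If $\mathcal Z$ is the product of $\mathcal F^A$ and an arbitrary independent filtration $\mathcal C$, then $\mathcal C$ is Brownian of dimension $n-k$.*
2. *If $A$ is complementable in some extension of $\mathcal Z$, then it is complementable in $\mathcal Z$.*

*Proof.* In assertion 1, $\mathcal C$ is immersed in $\mathcal Z$ and has multiplicity $n-k$, so Corollary 7 applies.

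For assertion 2, write $A=\int H\,dZ$, where $Z$ generates $\mathcal Z$. Completing $H$ to a predictable orthogonal matrix gives a Brownian motion $(A,\beta)$ that represents $\mathcal Z$. Now apply (b)⇒(a) of Theorem B. ∎

In particular, adding independent Brownian noise never makes a non-complementable Brownian motion complementable.

### Quadratic martingales

Let $Z$ be a Brownian motion in $\mathbb R^n$. For a real $n\times n$ matrix $C$, put $M^C=\int(CZ)\cdot dZ$. The problem of identifying the filtration of $M^C$ as a Brownian one goes back to Yor [19]; see [1, 13, 19] for earlier results. Theorem A handles all matrices, and all families of matrices, at once.

**Corollary 9.** *Let $\mathcal S$ be a set of real $n\times n$ matrices. Let $\mathcal L$ be the smallest linear space that contains $\mathcal S$ and is closed under $C\circ D=\frac12(C^\top D+D^\top C)$. Then the filtration $\mathcal F$ generated by $(M^C)_{C\in\mathcal S}$ is Brownian, of dimension*
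$$m=\max_{x\in\mathbb R^n}\dim\{Cx:C\in\mathcal L\}.$$

*Proof.* By Itô's formula,
$$\frac{d}{dt}\langle M^C,M^D\rangle_t=(CZ_t)\cdot(DZ_t)=2M_t^{C\circ D}+t\operatorname{tr}(C\circ D).\tag{9}$$
So $M^C$ is $\mathcal F$-adapted for every $C\in\mathcal L$. Let $(C_i)$ be a basis of $\mathcal L$, and put $M=(M^{C_i})_i$. Then $M$ generates $\mathcal F$. By (9), $d\langle M^i,M^j\rangle_t=a_{ij}(t,M_t)\,dt$ with each $a_{ij}$ linear.

The operator $\frac12\sum a_{ij}(t,y)\partial_i\partial_j$ lowers the degree in $y$ of polynomials. For every polynomial $P$, Picard iteration therefore terminates and gives a polynomial solution of
$$\partial_tu+\tfrac12\sum a_{ij}\partial_i\partial_ju=0,\qquad u(T,\cdot)=P.$$
Itô's formula gives
$$P(M_T)=u(s,M_s)+\int_s^T\nabla u(t,M_t)\cdot dM_t.$$
By backward induction on the times, every polynomial in $M_{t_1},\dots,M_{t_l}$ is a constant plus the integral of an $\mathcal F$-predictable process against $M$.

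The coordinates of $M_t$ lie in the second Wiener chaos, so they have a finite exponential moment [10]. These polynomials are therefore dense in $L^2(\mathcal F_\infty)$. Thus $M$ represents $\mathcal F$, and $\mathcal F$ is immersed in $\mathcal F^Z$ by (P).

By (9), the multiplicity is $\dim\{CZ_t:C\in\mathcal L\}$. This equals $m$ unless $Z_t$ lies in a proper algebraic subset of $\mathbb R^n$, which has probability zero for each $t>0$. The conclusion follows from (8) and Theorem A. ∎
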